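\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\bkt}{\beta_{BKT}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}
\title{Long-range order for weakly coupled XY layers and the shift of the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\allowdisplaybreaks
\begin{document}
\maketitle

\begin{abstract}
We prove that a stack of planar XY models with interlayer coupling $J$ has long-range order as soon as the correlation length $\xi$ of a single layer exceeds a fixed power of $1/J$. Hence an arbitrarily weak coupling orders the whole Berezinskii--Kosterlitz--Thouless phase, including its critical point, with a magnetization between two powers of $J$. The three-dimensional transition takes place where $\log\xi$ is of order $\log(1/J)$. Given the Kosterlitz form of the planar correlation length, this is the $(\log J)^{-2}$ law predicted by Hikami and Tsuneto in 1980 \cite{HT}. The proof plays the infrared bound against a polynomial gain in the two-point function, which comes from spreading one unit of flux over many layers.
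\end{abstract}

\section{Introduction}
Let $L\geq4$ be even and $\T_L^d=(\Z/L\Z)^d$. We write the vertices of $\T_L^3$ as $z=(x,k)$, where $x\in\T_L^2$ and $k\in\T_L^1$ is the index of the layer. The layered XY model is a random configuration $\theta:\T_L^3\to\mathbb{R}/2\pi\Z$ with law
\[
\mathbb{P}(d\theta)\propto\exp\Big(\beta\sum_{k}\sum_{x\sim y}\cos(\theta_{(x,k)}-\theta_{(y,k)})+J\sum_k\sum_x\cos(\theta_{(x,k)}-\theta_{(x,k+1)})\Big)d\theta,
\]
where $\beta>0$ is the coupling inside the layers, $J>0$ is the coupling between them, and each edge is counted once. We set $\sigma_z=e^{i\theta_z}$ and $G_L(z,w)=\E\cos(\theta_z-\theta_w)$. For small $J$, this is the basic model of layered superconductors, superfluids and easy-plane magnets.

\begin{defn}
The order parameter and the critical coupling of the layered XY model are
\[
M(\beta,J):=\liminf_{L\to\infty}\frac{1}{|\T_L^3|^2}\sum_{z,w}G_L(z,w),\qquad \beta_c(J):=\inf\{\beta>0:M(\beta,J)>0\}.
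\]
The model has long-range order if $M(\beta,J)>0$.
\end{defn}

For $J=0$ the layers are independent. Let $g_\beta(x)$ be the two-point function of the XY model on $\Z^2$, defined as a limit with free boundary conditions, and let
\[
\frac{1}{\xi(\beta)}:=-\lim_{n\to\infty}\frac1n\log g_\beta(ne_1),\qquad \bkt:=\sup\{\beta:\xi(\beta)<\infty\}.
\]
A single layer is never ordered, since $g_\beta$ decays at least like a power \cite{MS}. Fr\"ohlich and Spencer \cite{FS} proved that nevertheless $\bkt<\infty$; see \cite{vEL} for a second proof. The interval $[\bkt,\infty)$ is the Berezinskii--Kosterlitz--Thouless (BKT) phase.

The expected effect of a small $J$ has been known for a long time. Berezinskii and Blank \cite{BB} argued that any $J>0$ turns the algebraic decay into true order, with a magnetization that is a power of $J$. Hikami and Tsuneto \cite{HT} predicted that the critical point approaches the planar one extremely slowly:
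\begin{equation}
\label{HTlaw}
\bkt-\beta_c(J)\asymp\frac{1}{(\log J)^2}\qquad\text{as }J\to0.
\end{equation}
This law combines two statements. The first is three-dimensional: the stack orders when $\xi(\beta)$ reaches a power of $1/J$. The second is the essential singularity found by Kosterlitz \cite{Kos} for a single layer,
\begin{equation}
\label{Klaw}
\log\xi(\beta)\asymp(\bkt-\beta)^{-1/2}\qquad\text{as }\beta\uparrow\bkt.
\end{equation}
The same picture underlies the interpretation of experiments on layered magnets \cite{BH}. It is not a general feature of layered systems with $U(1)$ symmetry. With suitable gradient couplings between the layers, the algebraic decay is predicted to survive at $J>0$ in a so-called sliding phase \cite{OLT}.

The classical route to long-range order is the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}, see also \cite{FILS}. For a nonzero momentum $p\in\frac{2\pi}{L}\T_L^3$ it states that
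\begin{equation}
\label{IR}
\sum_{z}G_L(0,z)e^{ip\cdot z}\leq\frac{1}{\beta(2-\cos p_1-\cos p_2)+J(1-\cos p_3)}.
\end{equation}
The average of the right side over $p$ grows like $\frac{1}{2\pi\beta}\log\frac1J$ in infinite volume. So the usual summation of (\ref{IR}) gives only $\beta_c(J)=O(\log\frac1J)$, a bound that diverges as $J\to0$. In the other direction, the inequality of Lieb and Rivasseau \cite{Lieb,Riv} shows that there is no order when $J$ times the planar susceptibility is less than $1$. To our knowledge, even the convergence $\beta_c(J)\to\bkt$ has not been established.

Here we prove the three-dimensional statement behind (\ref{HTlaw}). The starting point is that, without long-range order, (\ref{IR}) forces the correlations inside a layer to decay at least like $J^{-1/2}|x|^{-1}$ on average. At very low temperature this is already incompatible with the lower bound on $g_\beta$ from \cite{FS}. Near $\bkt$, however, the classical lower bound is of order $|x|^{-1}$ \cite{Lieb,Riv,vEL}, which is exactly on the borderline. We show that the other layers improve this bound by a power of $|x|$, with an exponent that does not depend on $J$. Finer information on the planar model has recently been announced in \cite{OAI1,OAI2}, but our proof needs none of it.

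\section{Main results}
Our main theorem is a criterion for long-range order in terms of a single layer.

\begin{thm}
\label{Main0}
There exists a constant $K<\infty$ such that for all $0<J\leq\frac12$ and $\beta>0$,
\begin{equation}
\xi(\beta)\geq J^{-K}\quad\Longrightarrow\quad M(\beta,J)\geq J^{K}.
\end{equation}
In particular, the layered XY model has long-range order for every $\beta\geq\bkt$ and every $J>0$.
\end{thm}

Thus the nearest-neighbour model has no sliding phase anywhere in the BKT regime. The criterion is optimal up to the value of $K$, and so it locates the transition.

\begin{thm}
\label{Shift0}
Let $0<J\leq\frac12$. If $\xi(\beta)<\frac14J^{-1/2}$, then $G_L$ decays exponentially, uniformly in $L$. Moreover,
\begin{equation}
\label{window}
\tfrac14J^{-1/2}\leq\xi\big(\beta_c(J)\big)\leq J^{-K}.
\end{equation}
In particular $\beta_c(J)<\bkt$, and $\beta_c(J)\to\bkt$ as $J\to0$.
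\end{thm}

Theorem \ref{Shift0} is unconditional. By taking logarithms in (\ref{window}), we see that the planar law (\ref{Klaw}) implies the Hikami--Tsuneto law (\ref{HTlaw}). We do not prove (\ref{Klaw}) here. The true exponent in (\ref{window}) should be $4/7$, and we have not tried to make $K$ small.

The last result is the power law for the magnetization. Note that $M$ plays the role of the squared magnetization.

\begin{thm}
\label{Mag0}
Let $\beta\geq\bkt$. There exists $C(\beta)<\infty$ such that for all $0<J\leq\frac12$,
\begin{equation}
J^{K}\leq M(\beta,J)\leq C(\beta)J^{\frac{1}{4\pi\beta}}.
\end{equation}
If $g_\beta(x)\geq c\,(1+|x|)^{-\eta}$ for all $x$, with $c>0$ and $\eta<1$, then also $M(\beta,J)\geq c'J^{\frac{\eta}{2-2\eta}}$ for some $c'>0$ independent of $J$.
\end{thm}

For the spin-wave value $\eta=\frac{1}{2\pi\beta}$, the exponents $\frac{1}{4\pi\beta}$ and $\frac{\eta}{2-2\eta}$ agree to leading order in $1/\beta$.

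Let us explain where the polynomial gain comes from. In the Fourier expansion, the two-point function is a sum over integer currents that carry one unit of flux from one point to the other. Put both points in layer $0$, on opposite sides of a wide annulus. If the layer is isolated, the flux has to cross the annulus inside layer $0$. In the stack, Gaussian domination shows that many neighbouring layers are almost as likely to carry flux as layer $0$ is. On the other hand, a complex shift in the style of McBryan and Spencer \cite{MS} shows that only a few of them carry any. So layer $0$ rarely carries flux. An inequality of the type proved by Regev and Stephens-Davidowitz \cite{RSD} then shows that this can happen only if the stack is much more correlated than the isolated layer.

Section \ref{SecIR} collects the classical inequalities and reduces long-range order to a lower bound at one scale. Section \ref{SecFlux} contains the three estimates on the flux that we have just described. We prove Theorem \ref{Main0} in Section \ref{SecLRO}, and Theorems \ref{Shift0} and \ref{Mag0} in Section \ref{SecShift}. Appendix \ref{App} proves the XY version of the inequality of \cite{RSD}.

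Throughout, $|x|$ is the sup norm, $\Lambda_n=\{x\in\Z^2:|x|\leq n\}$ and $\partial\Lambda_n=\{x\in\Z^2:|x|=n\}$. Unless stated otherwise, $c$ and $C$ are positive absolute constants that may change from line to line.

\section{Correlation Inequalities and a Finite-size Criterion}
\label{SecIR}
We use three classical results. In the first two, the XY model lives on an arbitrary finite graph and has arbitrary non-negative couplings.

\medskip
\noindent\textbf{Ginibre's inequality} \cite{Gin}. For integer vectors $s,t$ indexed by the vertices, $\E\cos(s\cdot\theta)\geq0$ and the covariance of $\cos(s\cdot\theta)$ and $\cos(t\cdot\theta)$ is non-negative. In particular, two-point functions are non-decreasing in all couplings.

\medskip
\noindent\textbf{The Lieb--Rivasseau inequality} \cite{Lieb,Riv}. Let $\mathcal G$ be a subgraph containing $z$. Let $B$ be a set of vertices of $\mathcal G$ which contains every vertex of $\mathcal G$ incident to an edge outside $\mathcal G$. If $w\in B$ or $w\notin\mathcal G$, then
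\begin{equation}
\label{LR}
\E\cos(\theta_z-\theta_w)\leq\sum_{y\in B}\E_{\mathcal G}\cos(\theta_z-\theta_y)\cdot\E\cos(\theta_y-\theta_w),
\end{equation}
where $\E_{\mathcal G}$ refers to the model on $\mathcal G$ alone.

\medskip
\noindent\textbf{Gaussian domination} \cite{FSS}. Let $\nu$ be a compactly supported probability measure on $\mathbb{R}^D$, and let $(S_k)_{k\in\T_L^1}$ have law proportional to $\exp(J\sum_kS_k\cdot S_{k+1})\prod_k\nu(dS_k)$. Then for all $h_k\in\mathbb{R}^D$,
\begin{equation}
\label{GD}
\E\exp\Big(\sum_kh_k\cdot(S_{k+1}-S_k)\Big)\leq\exp\Big(\frac{1}{2J}\sum_k\|h_k\|_2^2\Big).
\end{equation}

We write $I_j$ for the modified Bessel functions, so that $e^{b\cos t}=\sum_{j\in\Z}I_j(b)e^{ijt}$. Moving one argument of a two-point function to the free end of a pendant edge with coupling $b$ multiplies it by $I_1(b)/I_0(b)\leq b/2$.

The first lemma contains all that we need to know about a single layer. It is standard (compare \cite{vEL}), and we include the short proof. Let
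\[
\varphi_n(\beta):=\sum_{y\in\partial\Lambda_n}\E_{\Lambda_n}\cos(\theta_0-\theta_y),
\]
where $\E_{\Lambda_n}$ is the planar model on $\Lambda_n$ with coupling $\beta$.

\begin{lem}
\label{Planar}
For all $\beta>0$, $x\in\Z^2$ and $n\geq1$,
\begin{equation}
\label{phi}
g_\beta(x)\leq e^{-|x|/\xi(\beta)},\qquad e^{-n/\xi(\beta)}\leq\varphi_n(\beta)\leq8ne^{-n/\xi(\beta)}.
\end{equation}
The function $\xi:(0,\infty)\to(0,\infty]$ is continuous and non-decreasing, and $\xi(\bkt)=\infty$. For $\beta<\frac12$ we have $1/\xi(\beta)\geq\log\frac{1}{2\beta}$; in particular $\xi(\beta)\geq2$ implies $\beta\geq\frac14$.
\end{lem}
\begin{proof}
On a finite graph, use rotation invariance to fix $\theta_y=0$. Then
\[
\E\cos(\theta_x-\theta_{x'})=\E[\cos\theta_x\cos\theta_{x'}]+\E[\sin\theta_x\sin\theta_{x'}]\geq\E\cos\theta_x\cdot\E\cos\theta_{x'}.
\]
Here we applied Ginibre's inequality to the first term. The second term is non-negative, as one sees by expanding the weight in powers of the $\cos\theta_v$ and $\sin\theta_v$. Hence $g_\beta(x+x')\geq g_\beta(x)g_\beta(x')$. By Fekete's lemma, the limit defining $\xi$ exists and $g_\beta(ne_1)\leq e^{-n/\xi}$. By reflection symmetry $g_\beta(x)^2\leq g_\beta(2|x|e_1)$, which gives the first bound in (\ref{phi}). The upper bound on $\varphi_n$ follows since $|\partial\Lambda_n|=8n$.

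Iterating (\ref{LR}) with translates of $\Lambda_n$ gives $g_\beta(kne_1)\leq\varphi_n^k$, and $k\to\infty$ yields the lower bound on $\varphi_n$. So the continuous non-increasing functions $-\frac1n\log\varphi_n$ converge uniformly to $1/\xi$. This proves continuity and monotonicity, and therefore $\xi(\bkt)=\infty$. Finally, (\ref{LR}) applied to the four edges at one vertex gives $g_\beta(ne_1)\leq(2\beta)^n$.
\end{proof}

For an integer $R\geq1$ and $L\geq40R$, we measure the correlations of the stack inside one layer by
\[
Q_L(R):=\frac{1}{R^2}\sum_{y\in\Lambda_{8R}}G_L\big((0,0),(y,0)\big).
\]

\begin{lem}
\label{Criterion}
For all $\beta,J>0$ and $R\geq1$,
\begin{equation}
M(\beta,J)\geq c\liminf_{L\to\infty}Q_L(R)-\frac{C}{R\sqrt{\beta J}}.
\end{equation}
\end{lem}
\begin{proof}
Let $\psi(y)=\prod_{i=1}^2(1-\frac{|y_i|}{16R})^+$, so that $\psi\geq\frac14$ on $\Lambda_{8R}$. Its Fourier transform is a product of Fej\'er kernels, and for $p_1,p_2\in[-\pi,\pi]$,
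\[
0\leq\widehat\psi(p_1,p_2)\leq\frac{CR^2}{(1+R^2p_1^2)(1+R^2p_2^2)}.
\]
Write $E=\beta(2-\cos p_1-\cos p_2)$. We use $G_L\geq0$, then Fourier inversion, and then (\ref{IR}) for the nonzero momenta:
\[
Q_L(R)\leq\frac{4}{R^2}\sum_y\psi(y)G_L\big((0,0),(y,0)\big)\leq\frac{C}{|\T_L^3|^2}\sum_{z,w}G_L(z,w)+\frac{4}{R^2L^3}\sum_{p\neq0}\frac{\widehat\psi(p_1,p_2)}{E+J(1-\cos p_3)}.
\]
For fixed $\beta,J,R$, the summand has an integrable singularity of order $\|p\|_2^{-2}$, so the last Riemann sum converges as $L\to\infty$. Moreover,
\[
\int_{-\pi}^{\pi}\frac{1}{E+J(1-\cos p_3)}\frac{dp_3}{2\pi}=\frac{1}{\sqrt{E(E+2J)}}\leq\frac{C}{\sqrt{\beta J(p_1^2+p_2^2)}}.
\]
After the substitution $t_i=Rp_i$, the limit of the last term is therefore at most
\[
\frac{C}{R\sqrt{\beta J}}\int_{\mathbb{R}^2}\frac{dt_1dt_2}{\sqrt{t_1^2+t_2^2}\,(1+t_1^2)(1+t_2^2)},
\]
and this integral is finite.
\end{proof}

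By Lemma \ref{Planar} and Ginibre's inequality, $Q_L(R)\geq c/R$ for $R\leq\xi(\beta)$. To apply Lemma \ref{Criterion}, we have to improve this by a factor larger than $J^{-1/2}$.

\section{The Flux through an Annulus}
\label{SecFlux}
In this section $\beta\leq\bkt$, $R$ is larger than a suitable absolute constant, and $L\geq40R$. We abbreviate $Q=Q_L(R)$ and set
\[
\kappa:=\frac{1}{24\max(1,\bkt)},\qquad\gamma:=\frac{\kappa}{8},\qquad r:=\lfloor R^{3/4}\rfloor,\qquad\ell:=\log\frac Rr,\qquad H:=\lfloor R^\gamma\rfloor.
\]

Remove all vertical edges $\{(x,k),(x,k+1)\}$ with $r<|x|<R$, and write $\E'$ for the expectation in the resulting model. This model is still invariant under vertical translations, and its two-point function is at most $G_L$. Let $A=\Lambda_{4R}\setminus\Lambda_R$, so that $R^2\leq|A|\leq81R^2$. The block spins on the two sides of the annulus are
\[
X_k:=\frac{1}{|\Lambda_r|}\sum_{x\in\Lambda_r}\sigma_{(x,k)},\qquad Y_k:=\frac{1}{|A|}\sum_{y\in A}\sigma_{(y,k)}.
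\]
The difference of two points of $\Lambda_{4R}$ lies in $\Lambda_{8R}$, so the definition of $Q$ gives
\begin{equation}
\label{blocks}
\E'\big[X_0\overline{Y_0}\big]\leq Q,\qquad\E'|Y_k|^2\leq Q,\qquad\E'|X_k|^2\leq\frac{R^2}{r^2}Q.
\end{equation}

We now pass to the Fourier expansion. Orient each remaining edge $e=(e^-,e^+)$, denote its coupling by $J_e\in\{\beta,J\}$, and put $\nabla_ef=f(e^+)-f(e^-)$. A current $j$ assigns an integer $j_e$ to each edge. Its weight is $\prod_eI_{j_e}(J_e)$, and $\dv j(z)$ is its net outflow at $z$. Let $Z'$ be the total weight of the currents with $\dv j=0$, which is the partition function.

\begin{defn}
For $x\in\Lambda_r$ and $y\in A$, let $\N_{x,y}$ be the measure on currents with $\dv j=\delta_{(x,0)}-\delta_{(y,0)}$ that gives $j$ the mass $\frac{1}{Z'}\prod_eI_{j_e}(J_e)$. Let $\N$ be the average of $\N_{x,y}$ over $x\in\Lambda_r$ and $y\in A$. The flux $W_k\in\Z$ is the net outflow of $j$ from $\Lambda_r\times\{k\}$ along horizontal edges.
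\end{defn}

These measures are not normalized. Their total masses are $|\N_{x,y}|=\E'[\sigma_{(x,0)}\overline{\sigma_{(y,0)}}]$ and $|\N|=\E'[X_0\overline{Y_0}]\leq Q$.

The flux can be smeared over the annulus. Define $u:\T_L^2\to[0,1]$ by $u(x)=1$ for $|x|\leq r$, by $u(x)=\frac1\ell\log\frac{R}{|x|}$ for $r\leq|x|\leq R$, and by $u(x)=0$ elsewhere. There are at most $12m$ edges between $\partial\Lambda_m$ and $\partial\Lambda_{m+1}$, and $m\log(1+\frac1m)\leq1$. So in one layer
\begin{equation}
\label{u}
\max_e|\nabla_eu|\leq\frac1\ell,\qquad\sum_e(\nabla_eu)^2\leq\frac{12}{\ell^2}\sum_{m=r}^{R-1}\log\Big(1+\frac1m\Big)=\frac{12}{\ell}.
\end{equation}
The region $r<|x|<R$ contains no sources and no vertical edges, so the horizontal current is conserved there. Summation by parts gives $W_k=-\sum_{e\subset\text{layer }k}j_e\nabla_eu$. Resumming the Fourier series, we obtain for all complex numbers $\alpha_k$
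\begin{equation}
\label{twist}
\int e^{i\sum_k\alpha_kW_k}d\N=\E'\Big[X_0\overline{Y_0}\prod_k\rho_k(\alpha_k)\Big],
\end{equation}
where
\[
\rho_k(\alpha):=\exp\Big(\beta\sum_{e\subset\text{layer }k}\big[\cos(\nabla_e\theta-\alpha\nabla_eu)-\cos\nabla_e\theta\big]\Big).
\]
All sums converge absolutely, because $I_j(b)$ decays faster than exponentially in $j$. In the same way, for real $\alpha$, $\E'\rho_k(\alpha)$ is the characteristic function of $W_k$ under the probability measure on currents without sources. In particular,
\begin{equation}
\label{dia}
\E'\rho_k(\alpha)\leq1\qquad\text{for }\alpha\in\mathbb{R}.
\end{equation}

The first of our three estimates compares the stack with an isolated layer.

\begin{lem}
\label{Compare}
If $3R\leq\xi(\beta)$, then
\begin{equation}
Q\cdot\N(W_0\neq0)\geq\frac{c}{R^2}.
\end{equation}
\end{lem}
\begin{proof}
For $s\in\Z^{\T_L^2}$, let $F(s)\geq0$ be the expectation of $\cos(s\cdot\theta)$ in the planar model on $\T_L^2$. It is proportional to the total weight of the planar currents with divergence $s$. By Lemma \ref{RSDlem},
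\begin{equation}
\label{RSDineq}
F(s)F(q)\leq\sqrt{F(s+q)F(s-q)}.
\end{equation}

Consider the currents on all the edges of the stack other than the horizontal edges of layer $0$. Let $w(q)$ be the total weight of those whose divergence is $-q$ on layer $0$ and zero elsewhere. Reversing all currents shows that $w(q)=w(-q)$. We rescale $w$ so that $\sum_qw(q)F(q)=1$, which amounts to dividing by $Z'$.

Fix $x\in\Lambda_r$ and $y\in A$, and let $s=\delta_x-\delta_y$. Given $q$, the horizontal current of layer $0$ has divergence $s+q$ under $\N_{x,y}$. Thus $W_0=1+q(\Lambda_r)$, where $q(\Lambda_r)=\sum_{v\in\Lambda_r}q_v$, and
\[
|\N_{x,y}|=\sum_qw(q)F(s+q)=\sum_qw(q)F(s-q),\qquad\N_{x,y}(W_0\geq1)=\sum_{q:\,q(\Lambda_r)\geq0}w(q)F(s+q).
\]
We apply (\ref{RSDineq}), the symmetry $q\to-q$, and the Cauchy--Schwarz inequality:
\begin{align*}
F(s)=\sum_qw(q)F(s)F(q)&\leq2\sum_{q:\,q(\Lambda_r)\geq0}w(q)\sqrt{F(s+q)F(s-q)}\\
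&\leq2\sqrt{\N_{x,y}(W_0\neq0)\cdot|\N_{x,y}|}.
\end{align*}
Averaging over $x,y$ and using Cauchy--Schwarz once more, we get
\begin{equation}
\label{avg}
\frac{1}{|\Lambda_r||A|}\sum_{x\in\Lambda_r}\sum_{y\in A}F(\delta_x-\delta_y)\leq2\sqrt{\N(W_0\neq0)\cdot Q}.
\end{equation}
For $x\in\Lambda_r$ and $2R<n\leq3R$, the sets $x+\partial\Lambda_n$ are disjoint subsets of $A$. By Ginibre's inequality and (\ref{phi}),
\[
\sum_{y\in A}F(\delta_x-\delta_y)\geq\sum_{n=2R+1}^{3R}\varphi_n(\beta)\geq e^{-1}R.
\]
So the left side of (\ref{avg}) is at least $1/(81eR)$.
\end{proof}

The second estimate says that few layers carry flux.

\begin{lem}
\label{Few}
We have
\begin{equation}
\frac1H\sum_{k=0}^{H-1}\N(W_k\neq0)\leq\frac{2\log R}{H}Q+\frac{1}{R^2}.
\end{equation}
\end{lem}
\begin{proof}
Let $\lambda=\kappa\ell$. By (\ref{u}) we have $|\lambda\nabla_eu|\leq1$. Since $\cosh t-1\leq t^2$ for $|t|\leq1$, every configuration satisfies
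\[
|\rho_k(\pm i\lambda)|\leq\exp\Big(\beta\sum_e\big[\cosh(\lambda\nabla_eu)-1\big]\Big)\leq e^{12\beta\kappa^2\ell}\leq e^{\lambda/2}.
\]
Take a set $\mathcal K$ of $n$ layers and signs $\varepsilon_k=\pm1$ for $k\in\mathcal K$. We use (\ref{twist}) with $\alpha_k=-i\varepsilon_k\lambda$ on $\mathcal K$ and $\alpha_k=0$ elsewhere. As $|X_0\overline{Y_0}|\leq1$ and $\ell\geq\frac14\log R$, Markov's inequality gives
\[
\N\big(\varepsilon_kW_k\geq1\text{ for all }k\in\mathcal K\big)\leq e^{-n\lambda/2}\leq R^{-\gamma n}.
\]
Let $U$ be the number of $k\in\{0,\dots,H-1\}$ with $W_k\neq0$, and take $n=\lceil\log R\rceil$. A union bound over $\mathcal K$ and the signs shows that, for large $R$,
\[
\N(U\geq n)\leq\binom Hn2^nR^{-\gamma n}\leq\frac{2^n}{n!}\leq\frac{1}{R^2}.
\]
Therefore $\int U\,d\N\leq n|\N|+HR^{-2}\leq2Q\log R+HR^{-2}$, and it remains to divide by $H$.
\end{proof}

The third estimate says that layer $0$ is not special, although it contains both sources. This is the only place in this section where the strength of the vertical coupling matters.

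\begin{lem}
\label{Exchange}
For $0\leq k<H$,
\begin{equation}
\big|\N(W_k\neq0)-\N(W_0\neq0)\big|\leq\frac Cr\sqrt{\frac{HQ}{J}}.
\end{equation}
\end{lem}
\begin{proof}
Let $D_k=1-\frac{1}{2\pi}\int_{-\pi}^\pi\rho_k(\alpha)d\alpha$. Since $W_k$ is an integer, (\ref{twist}) and vertical translation invariance give
\[
\N(W_k\neq0)=\E'\big[X_0\overline{Y_0}D_k\big]=\E'\big[X_{-k}\overline{Y_{-k}}D_0\big].
\]
With norms taken under $\E'$, H\"older's inequality bounds the difference in the statement by
\begin{equation}
\label{holder}
\|D_0\|_4\Big(\|X_{-k}-X_0\|_4\,\|Y_0\|_2+\|X_{-k}\|_2\,\|Y_{-k}-Y_0\|_4\Big).
\end{equation}

We first bound $D_0$. For real $t$ and $v$, Taylor's formula gives $|\cos(t-v)-\cos t-v\sin t|\leq v^2/2$. Applying this with $v$ and with $4v$, we find
\[
4\big[\cos(t-v)-\cos t\big]\leq\cos(t-4v)-\cos t+10v^2.
\]
Together with (\ref{u}), this yields $\rho_0(\alpha)^4\leq e^{120\beta\alpha^2/\ell}\rho_0(4\alpha)$ for real $\alpha$. By (\ref{dia}) and Minkowski's inequality, $\|D_0\|_4\leq C$.

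Next, let $S_k$ be the real vector that lists $(\cos\theta_{(x,k)},\sin\theta_{(x,k)})$ over those $x$ at which the vertical edges were kept. Let $\nu$ be the law of this vector in an isolated layer. Under $\E'$, the sequence $(S_k)$ has exactly the form required in (\ref{GD}). All points of $\Lambda_r$ and $A$ have kept their vertical edges, so $X_k$ and $Y_k$ are linear functions of $S_k$. Writing $X_{-k}-X_0$ as a sum of $k$ increments, we obtain for real $t$
\[
\E'\exp\big(t\operatorname{Re}(X_{-k}-X_0)\big)\leq\exp\Big(\frac{t^2k}{2J|\Lambda_r|}\Big).
\]
The same holds for the imaginary part, and for $Y$ with $|A|$ in place of $|\Lambda_r|$. These sub-Gaussian bounds imply
\[
\|X_{-k}-X_0\|_4\leq\frac Cr\sqrt{\frac HJ},\qquad\|Y_{-k}-Y_0\|_4\leq\frac CR\sqrt{\frac HJ}.
\]
Finally, $\|Y_0\|_2\leq\sqrt Q$ and $\|X_{-k}\|_2\leq\frac Rr\sqrt Q$ by (\ref{blocks}). Inserting these bounds into (\ref{holder}) finishes the proof.
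\end{proof}

\section{Long-range Order of the Layered XY Model}
\label{SecLRO}
Put together, the three estimates of Section \ref{SecFlux} give the polynomial gain. We keep the notation of that section and let $a:=\gamma/4$.

\begin{lem}
\label{Gain}
There exists an absolute constant $R_0$ with the following property. If $\beta\leq\bkt$, $R_0\leq R\leq\xi(\beta)/3$, $J\geq R^{-a}$ and $L\geq40R$, then
\begin{equation}
Q_L(R)\geq R^{-1+a}.
\end{equation}
\end{lem}
\begin{proof}
We average Lemma \ref{Exchange} over $k$ and apply Lemma \ref{Few} to bound $\N(W_0\neq0)$. Lemma \ref{Compare} then gives
\[
c\leq R^2Q\Big(\frac{2\log R}{H}Q+\frac{1}{R^2}+\frac Cr\sqrt{\frac{HQ}{J}}\Big).
\]
Suppose that $Q<R^{-1+a}$. Since $H=\lfloor R^{4a}\rfloor$, $r=\lfloor R^{3/4}\rfloor$ and $J\geq R^{-a}$, the right side is at most
\[
C\big(R^{-2a}\log R+R^{-1+a}+R^{-\frac14+4a}\big).
\]
As $4a=\gamma\leq\frac{1}{192}$, this tends to $0$ when $R\to\infty$. We get a contradiction once $R_0$ is large enough.
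\end{proof}

We can now prove Theorem \ref{Main0}, which we state again.

\begin{thm}
\label{Main}
There exists a constant $K<\infty$ such that for all $0<J\leq\frac12$ and $\beta>0$, the condition $\xi(\beta)\geq J^{-K}$ implies $M(\beta,J)\geq J^K$. In particular, $M(\beta,J)>0$ for every $\beta\geq\bkt$ and every $J>0$.
\end{thm}
\begin{proof}
By Ginibre's inequality, $M$ is non-decreasing in $\beta$ and in $J$. Since $\xi(\bkt)=\infty$, we may assume that $\beta\leq\bkt$, and the second claim follows from the first.

Let $J_0$ be a small absolute constant. Suppose first that $J\leq J_0$ and $\xi(\beta)\geq J^{-2/a}$, and take $R=\lceil J^{-1/a}\rceil$. If $J_0$ is small enough, then $R\geq R_0$ and $3R\leq J^{-2/a}\leq\xi(\beta)$. We also have $J\geq R^{-a}$, and $\beta\geq\frac14$ by Lemma \ref{Planar}. Lemmas \ref{Criterion} and \ref{Gain} give
\[
M(\beta,J)\geq\frac1R\Big(cR^a-\frac{C}{\sqrt J}\Big)\geq\frac1R\Big(\frac cJ-\frac{C}{\sqrt J}\Big)\geq\frac1R\geq J^{2/a},
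\]
after decreasing $J_0$ if necessary.

Now choose $K\geq2/a$ such that $2^{-K}\leq J_0^{2/a}$. The case $J\leq J_0$ is covered by the previous paragraph. If $J_0<J\leq\frac12$ and $\xi(\beta)\geq J^{-K}$, then $\xi(\beta)\geq2^K\geq J_0^{-2/a}$. Hence $M(\beta,J)\geq M(\beta,J_0)\geq J_0^{2/a}\geq J^K$.
\end{proof}

\section{The Critical Temperature and the Magnetization}
\label{SecShift}
We begin with Theorem \ref{Shift0}. Its first assertion is the classical consequence of (\ref{LR}) mentioned in the introduction, and the new part is the upper bound on $\xi(\beta_c(J))$.

\begin{thm}
Let $0<J\leq\frac12$. If $\xi(\beta)<\frac14J^{-1/2}$, then $G_L$ decays exponentially, uniformly in $L$. Moreover, $\frac14J^{-1/2}\leq\xi(\beta_c(J))\leq J^{-K}$. In particular $\beta_c(J)<\bkt$, and $\beta_c(J)\to\bkt$ as $J\to0$.
\end{thm}
\begin{proof}
By (\ref{phi}), the planar susceptibility satisfies
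\[
\chi:=\sum_{x\in\Z^2}g_\beta(x)\leq1+\sum_{n\geq1}8ne^{-n/\xi}\leq1+8\xi^2.
\]
So $\xi<\frac14J^{-1/2}$ implies $J\chi<J+\frac12\leq1$. Since $\varphi_n\to0$, we can fix $n$ with $\vartheta:=J\chi+\beta\varphi_n<1$.

Let $L\geq2n+4$. Let $\mathcal G$ consist of the horizontal box of radius $n$ around $z$, together with all horizontal and vertical edges that leave this box. Let $B$ be the set of outer endpoints of those edges. They are pendant edges of $\mathcal G$. Each vertex of the box has two vertical ones, and each boundary vertex has at most two horizontal ones. Therefore
\[
\sum_{y\in B}\E_{\mathcal G}\cos(\theta_z-\theta_y)\leq2\cdot\frac J2\,\chi+2\cdot\frac\beta2\,\varphi_n=\vartheta.
\]
Iterating (\ref{LR}) gives $G_L(z,w)\leq\vartheta^{\lfloor|z-w|/(n+1)\rfloor}$, where $|z-w|$ is the sup distance on the torus. This is the exponential decay, and it implies $M(\beta,J)=0$.

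By Lemma \ref{Planar}, the above applies to all small $\beta$, so $\beta_c(J)>0$. By Theorem \ref{Main}, $\beta_c(J)$ is finite. For $\beta>\beta_c(J)$ we have $M>0$, hence $\xi(\beta)\geq\frac14J^{-1/2}$. For $\beta<\beta_c(J)$ we have $M=0$, hence $\xi(\beta)<J^{-K}$ by Theorem \ref{Main}. Both bounds pass to $\beta_c(J)$ by the continuity of $\xi$. The last two assertions follow because $\xi$ is non-decreasing, and finite exactly on $(0,\bkt)$.
\end{proof}

We finish with Theorem \ref{Mag0}. For the upper bound we perform the complex shift of \cite{MS} inside single layers.

\begin{thm}
Let $\beta\geq\bkt$ and $0<J\leq\frac12$. Then $J^K\leq M(\beta,J)\leq C(\beta)J^{\frac{1}{4\pi\beta}}$. If $g_\beta(x)\geq c\,(1+|x|)^{-\eta}$ for all $x$, with $c>0$ and $\eta<1$, then $M(\beta,J)\geq c'J^{\frac{\eta}{2-2\eta}}$ for some $c'>0$ independent of $J$.
\end{thm}
\begin{proof}
In this proof the constants may depend on $\beta$ and on the assumed bound for $g_\beta$, but not on $J$. The bound $M\geq J^K$ is contained in Theorem \ref{Main}.

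Under the assumption on $g_\beta$, Ginibre's inequality gives $\liminf_LQ_L(R)\geq cR^{-\eta}$. So Lemma \ref{Criterion} yields $M\geq cR^{-\eta}-CJ^{-1/2}R^{-1}$. Take $R=\lceil C_1J^{-\frac{1}{2-2\eta}}\rceil$, with $C_1$ so large that the second term is at most half of the first. This gives the improved lower bound.

For the upper bound, shifting the contour $\theta\to\theta+ih$ by a real function $h$ on $\T_L^3$ and taking absolute values gives
\begin{equation}
\label{shift}
G_L(z,w)\leq\exp\Big(-(h_z-h_w)+\sum_eJ_e\big[\cosh(\nabla_eh)-1\big]\Big),
\end{equation}
where the sum runs over all edges of $\T_L^3$. Let $s=J^{-1/2}$ and $\mu=\frac{1}{2\pi\beta}$. Note that $\mu<1$, since $\beta\geq\frac14$. Consider the planar profile
\[
b(x):=\mu\max\Big(0,\log\frac{s}{1+\|x\|_2}\Big).
\]
For $|z-w|>2s+2$, let $h$ be a copy of $b$ centred at $z$ in the layer of $z$, minus a copy of $b$ centred at $w$ in the layer of $w$. No edge touches both supports, and $h_z-h_w=2\mu\log s$. For each copy, the horizontal edges contribute
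\[
\beta\sum_e\big[\cosh(\nabla_eb)-1\big]=\pi\beta\mu^2\log s+O(1)
\]
to the sum in (\ref{shift}), and the vertical edges contribute at most
\[
2J\sum_{\|x\|_2\leq s}\Big(\frac{s}{1+\|x\|_2}\Big)^{\mu}\leq CJs^2=C.
\]
Hence $G_L(z,w)\leq Cs^{-2\mu+2\pi\beta\mu^2}=CJ^{\frac{1}{4\pi\beta}}$ whenever $|z-w|>2s+2$. The remaining pairs do not contribute to $M$ in the limit $L\to\infty$.
\end{proof}

\appendix
\section{A correlation inequality}
\label{App}
Regev and Stephens-Davidowitz \cite{RSD} proved the following inequality for periodic Gaussians, which covers the Villain interaction. For the XY interaction, their Cauchy--Schwarz argument can be carried out in the duplicated variables of Ginibre \cite{Gin}. We make no claim of novelty for this version.

\begin{lem}
\label{RSDlem}
Consider the XY model on a finite graph $(V,\mathcal E)$ with couplings $J_e\geq0$, and let $F(s)=\E\cos(s\cdot\theta)$ for $s\in\Z^V$. Then for all $s,q\in\Z^V$,
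\begin{equation}
F(s)^2F(q)^2\leq F(s+q)F(s-q).
\end{equation}
\end{lem}
\begin{proof}
All integrals are taken with respect to the Haar probability measure on $(\mathbb{R}/2\pi\Z)^V$, and $Z$ denotes the partition function. By the symmetry $\theta\to-\theta$,
\[
F(s)F(q)=\frac{1}{Z^2}\iint e^{is\cdot\theta+iq\cdot\theta'}\exp\Big(\sum_eJ_e\big[\cos\nabla_e\theta+\cos\nabla_e\theta'\big]\Big)d\theta\,d\theta'.
\]
The map $(\phi,\psi)\mapsto(\theta,\theta')=(\phi+\psi,\phi-\psi)$ is a surjective homomorphism of a compact group, so it preserves Haar measure. In the new variables,
\[
\cos\nabla_e\theta+\cos\nabla_e\theta'=2\cos\nabla_e\phi\cos\nabla_e\psi,\qquad s\cdot\theta+q\cdot\theta'=(s+q)\cdot\phi+(s-q)\cdot\psi.
\]
Expanding the exponential, we get
\begin{equation}
\label{gram}
F(s)F(q)=\sum_{n\in\Z_{\geq0}^{\mathcal E}}\omega_n\,c_n(s+q)\,c_n(s-q),
\end{equation}
where
\[
\omega_n:=\frac{1}{Z^2}\prod_e\frac{(2J_e)^{n_e}}{n_e!}\geq0,\qquad c_n(t):=\int e^{it\cdot\phi}\prod_e(\cos\nabla_e\phi)^{n_e}d\phi\in\mathbb{R}.
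\]
Taking $q=0$ in (\ref{gram}) shows that $F(t)=\sum_n\omega_nc_n(t)^2$ for every $t\in\Z^V$. The lemma is now the Cauchy--Schwarz inequality applied to (\ref{gram}).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} V.~L. Berezinskii and A.~Ya. Blank, Thermodynamics of layered isotropic magnets at low temperatures, \emph{Sov. Phys. JETP} 37 (1973), 369.
\bibitem{BH} S.~T. Bramwell and P.~C.~W. Holdsworth, Magnetization and universal sub-critical behaviour in two-dimensional XY magnets, \emph{J. Phys.: Condens. Matter} 5 (1993), L53.
\bibitem{vEL} D. van Engelenburg and M. Lis, An elementary proof of phase transition in the planar XY model, \emph{Comm. Math. Phys.} 399 (2023), 85--104.
\bibitem{FILS} J. Fr\"ohlich, R. Israel, E.~H. Lieb and B. Simon, Phase transitions and reflection positivity. I, \emph{Comm. Math. Phys.} 62 (1978), 1--34.
\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976), 79--95.
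\bibitem{FS} J. Fr\"ohlich and T. Spencer, The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas, \emph{Comm. Math. Phys.} 81 (1981), 527--602.
\bibitem{Gin} J. Ginibre, General formulation of Griffiths' inequalities, \emph{Comm. Math. Phys.} 16 (1970), 310--328.
\bibitem{HT} S. Hikami and T. Tsuneto, Phase transition of quasi-two dimensional planar system, \emph{Prog. Theor. Phys.} 63 (1980), 387--401.
\bibitem{Kos} J.~M. Kosterlitz, The critical properties of the two-dimensional $xy$ model, \emph{J. Phys. C} 7 (1974), 1046--1060.
\bibitem{Lieb} E.~H. Lieb, A refinement of Simon's correlation inequality, \emph{Comm. Math. Phys.} 77 (1980), 127--135.
\bibitem{MS} O.~A. McBryan and T. Spencer, On the decay of correlations in $SO(n)$-symmetric ferromagnets, \emph{Comm. Math. Phys.} 53 (1977), 299--302.
\bibitem{OLT} C.~S. O'Hern, T.~C. Lubensky and J. Toner, Sliding phases in XY models, crystals, and cationic lipid-DNA complexes, \emph{Phys. Rev. Lett.} 83 (1999), 2745--2748.
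\bibitem{OAI1} OpenAI, BKT universality for height and planar spin fields, preprint (2026), \url{https://github.com/openai/math}.
\bibitem{OAI2} OpenAI, Critical center magnetization in the planar XY model, preprint (2026), \url{https://github.com/openai/math}.
\bibitem{RSD} O. Regev and N. Stephens-Davidowitz, An inequality for Gaussians on lattices, \emph{SIAM J. Discrete Math.} 31 (2017), 749--757.
\bibitem{Riv} V. Rivasseau, Lieb's correlation inequality for plane rotors, \emph{Comm. Math. Phys.} 77 (1980), 145--147.
\end{thebibliography}
\end{document}
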